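# Furstenberg rigidity fails in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct fully supported, mildly mixing, non-Haar invariant measures on Ledrappier's three-dot shift. We also construct infinite proper subshifts on which every nonzero translation is topologically weakly mixing. Both constructions extend to every mixing abelian group shift, of any rank. Thus the positive-characteristic analogues of Furstenberg's ×2, ×3 conjecture and of his topological theorem are false, even after all periodic obstructions are excluded. The entropy hypothesis in the rigidity theorems for linear cellular automata cannot be removed, and Einsiedler's question on intersection sets has a negative answer.

## 1. Introduction

Furstenberg [F] proved that the only infinite closed subset of the circle invariant under ×2 and ×3 is the circle itself. He conjectured that Lebesgue measure is the only nonatomic invariant probability measure. Rudolph [Ru] proved this for ergodic measures of positive entropy.

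The standard analogue in characteristic 2 is Ledrappier's shift [L],
$$X_{\rm Led}=\{x\in\mathbb F_2^{\mathbb Z^2}: x(v)+x(v+e_1)+x(v+e_2)=0\text{ for all }v\},$$
with $(\sigma^wx)(v)=x(v+w)$. Its dual group is $\mathbb F_2[t^{\pm1},(1+t)^{-1}]$, on which the two shifts act as multiplication by $t$ and $1+t$. Its points are the spacetime diagrams of the cellular automaton $1+\sigma$. Determining its invariant measures and closed invariant sets, and those of other linear cellular automata, is a long-standing problem. See [B, §14], [RY], and the recent account [T].

### Previous results

*Rigidity under entropy assumptions.* Host, Maass and Martínez [HMM] proved that a shift-ergodic measure of positive entropy on $\mathbb F_p^{\mathbb Z}$ that is invariant under $1+\sigma$ is Haar measure. Pivato [P1], Einsiedler [E2] and Sablik [Sa] extended this to much larger classes, assuming positive entropy and forms of total ergodicity.

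*Rigidity under mixing assumptions.* Schmidt [S, §29] and Pivato [P2] proved rigidity with no entropy assumption, for measures that are mixing of suitable order.

*Examples.* Kitchens and Schmidt [KS] obtained invariant sets and measures from subgroups invariant under a sublattice of $\mathbb Z^2$. Einsiedler [E1] iterated this construction and realized every possible directional entropy. Rowland and Yassawi [RY] constructed invariant sets and measures from automatic sequences.

Einsiedler asked whether every closed invariant set is an *intersection set* $\bigcap_n(Z_n+F_n)$. Here $F_n$ is finite and $Z_n$ is a closed subgroup invariant under some nonzero translation; see [RY, §5.2]. Kitchens [K] records the conjecture that every subsystem has an algebraic structure.

The examples above are all built on periodic grids. They leave open the essential question, whether rigidity holds once periodicity is excluded. To my knowledge, the only known totally ergodic invariant measures on $X_{\rm Led}$ were Haar measure and $\delta_0$.

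### New results

Write $|v|$ for the supremum norm on $\mathbb Z^d$. Say that an invariant probability measure has a *correlation gap* if, for some $\theta<1$,
$$\limsup_{|v|\to\infty}|\langle f\circ\sigma^v,g\rangle|\le\theta\,\|f\|_2\|g\|_2\tag{1}$$
for all $f,g\in L^2$ of mean zero. Then the action is mildly mixing: no nonconstant $f$ satisfies $f\circ\sigma^{v_j}\to f$ with $|v_j|\to\infty$. In particular every $\sigma^v$ with $v\ne0$ is weakly mixing, hence totally ergodic.

**Theorem 1.** For each $s>0$ there is an invariant probability measure $\mu_s$ on $X_{\rm Led}$ with
$$\mu_s\{x(0)=1\}=\tfrac12(1-e^{-2s}).$$
It has full support, satisfies (1) with $\theta=2/3$, and has zero entropy for every $\sigma^v$.

The measure is explicit. It is the law of the mod 2 sum of a Poisson process of infinite Sierpiński gaskets. Mild mixing cannot be strengthened to mixing here (Section 3).

A *group shift* is a closed shift-invariant subgroup of $G^{\mathbb Z^d}$, where $G$ is a finite abelian group. We call it mixing if its Haar measure is mixing.

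**Theorem 2.** Every nonzero mixing group shift carries pairwise singular invariant probability measures $\mu_s$, $s>0$. Each has full support and a correlation gap, and none is Haar measure. They converge to Haar measure as $s\to\infty$.

**Theorem 3.** Every nonzero mixing group shift $X$ contains an infinite closed invariant set $Y\ne X$ on which every $\sigma^v$, $v\neq0$, is topologically weakly mixing. The only intersection set containing $Y$ is $X$.

**Corollary 4.** Consider either of the following systems.

1. $\mathbb F_p^{\mathbb Z}$, with the shift and any finitely many nonzero linear cellular automata.
2. $\mathbb F_p((1/t))/\mathbb F_p[t]$, with multiplication by any finitely many nonconstant polynomials.

There are continuum many fully supported jointly invariant measures, and an infinite proper closed jointly invariant set, for which each nonscalar map in the family is weakly mixing.

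Sections 2 and 3 prove Theorem 1 and can be read alone. Sections 4–7 treat the general case.

Two ideas come from earlier work. Building stationary infinitely divisible processes from Poisson processes is classical; see [Ro]. Using Frobenius to produce subgroups invariant under sublattices goes back to [KS].

## 2. Poisson sums

**Lemma 5.** Let $\mathbb Z^d$ act by automorphisms on a nonzero compact metrizable zero-dimensional abelian group $X$. Let $m$ be an invariant Borel measure on $X\setminus\{0\}$ such that:

- **(a)** $0<m\{\chi\ne1\}<\infty$ for every nontrivial character $\chi$;
- **(b)** inequality (1) holds, with some $\theta<1$, for all $f,g\in L^2(m)$.

Let $\mu_s$ be the law of the sum of the points of a Poisson process of intensity $sm$. Then $\mu_s$ is invariant, has full support, and has a correlation gap with the same $\theta$. Moreover
$$\widehat\mu_s(\chi)=\exp\Big(s\int(\chi-1)\,dm\Big).\tag{2}$$

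*Proof.* By (a), $m$ is $\sigma$-finite, and almost surely each character is nontrivial on only finitely many points of the process. So the sum converges. Its law is invariant, and (2) is the exponential formula for Poisson processes.

In a finite quotient of $X$, the image of $\mu_s$ is a compound Poisson law. By (a), its possible jumps generate the quotient. Hence it charges every element, and $\mu_s$ has full support.

Let $\mathcal U_v$ be the Koopman operator on $L^2(m)$. By the chaos decomposition [LP, Ch. 18], the Koopman operator on mean-zero functions of the Poisson process is $\bigoplus_{n\ge1}\mathcal U_v^{\otimes n}$, restricted to symmetric tensors. Any sequence with $|v_j|\to\infty$ has a subsequence along which $\mathcal U_{v_j}$ converges weakly to an operator $V$. By (b), $\|V\|\le\theta$. The direct sums then converge weakly to $\bigoplus_{n\ge1}V^{\otimes n}$, which also has norm at most $\theta$. This gives (1) for the Poisson process, and hence for its factor $\mu_s$. ∎

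For $\chi\ne1$, (a) and (2) give $|\widehat\mu_s(\chi)|=e^{-sc_\chi}$ with $0<c_\chi<\infty$. So the $\mu_s$ are distinct and non-Haar. Being ergodic, they are pairwise singular. They tend to Haar measure as $s\to\infty$ and to $\delta_0$ as $s\to0$.

## 3. Ledrappier's shift: proof of Theorem 1

Let $\mathbb Z_2$ denote the 2-adic integers. Write $\alpha\in\mathbb Z_2^2$ as $\sum_{i\ge0}2^i\alpha_i$, with digits $\alpha_i\in\{0,1\}^2$. Put
$$Z_n=\{\alpha:\alpha_i\ne(1,1)\text{ for all }i\ge n\},\qquad Z=Z_0,\qquad \Omega=\bigcup_nZ_n .$$

**The gaskets.** For every $\beta\ne0$ in $\mathbb Z_2^2$,
$$1_Z(\beta)+1_Z(\beta-e_1)+1_Z(\beta-e_2)\equiv0\pmod 2.\tag{3}$$
To see this, let $\beta_i$ be the lowest nonzero digit.

- If $\beta_i=(1,1)$, then $\beta\notin Z$. Each of the other two points lies in $Z$ exactly when $\beta\in Z_{i+1}$.
- If $\beta_i=(1,0)$, then $\beta-e_2$ has $i$-th digit $(1,1)$. Each of the other two points lies in $Z$ exactly when $\beta\in Z_{i+1}$.
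- The case $\beta_i=(0,1)$ is symmetric.

By (3), for $\alpha\in\Omega\setminus\mathbb Z^2$ the configuration
$$x_\alpha(v)=1_Z(\alpha-v)$$
is a nonzero point of $X_{\rm Led}$. Also $\sigma^wx_\alpha=x_{\alpha-w}$.

**An infinite invariant measure.** Define $m$ on $Z_n$ as follows. Each of the $4^n$ choices of the first $n$ digits has mass $3^{-n}$. The later digits are independent and uniform on the three allowed values. These definitions are consistent and give a measure on $\Omega$ with $m(Z)=1$. (Quint [Q] studied a closely related measure on the compactified Pascal graph.)

Replacing one string of first $n$ digits by another preserves $m$. For almost every $\alpha$, neither coordinate is an ordinary integer, so adding a given $v\in\mathbb Z^2$ changes only finitely many digits. Hence $m$ is $\mathbb Z^2$-invariant. We apply Lemma 5 to its image under $\alpha\mapsto x_\alpha$.

**Condition (b).** For $0\ne b\in\mathbb Z^2$,
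$$m\{\alpha\in Z:\alpha+b\in Z\}\le 2/3.\tag{4}$$
Indeed, no carry arrives at the lowest nonzero digit $b_i$ of $b$. One of the three allowed values of $\alpha_i$ then produces the digit $(1,1)$.

Let $f,g$ vanish off $Z_n$ and depend on $Z_n$ only on $\alpha\bmod 2^n$. As $n$ varies, these functions are dense in $L^2(m)$. Write $\alpha\in Z_n$ as $a+2^n\alpha'$, with $a\in[0,2^n)^2$ and $\alpha'\in Z$. Then $\alpha+v\in Z_n$ exactly when $\alpha'+b\in Z$, where $b=\lfloor(a+v)/2^n\rfloor$. If $|v|\ge2^n$, then $b\ne0$. So (4) gives
$$|\langle f(\cdot+v),g\rangle|\le\tfrac23\,3^{-n}\sum_{a\bmod 2^n}|f(a+v\bmod 2^n)|\,|g(a)|\le\tfrac23\|f\|_2\|g\|_2 .$$

**Condition (a).** Each event $\{x_\alpha(v)=1\}$ has mass 1, which gives finiteness. The characters that are trivial almost everywhere form an ideal of $\mathbb F_2[t^{\pm1},(1+t)^{-1}]$. A nonzero ideal has finite index. In that case the image of $m$ would be a finite measure, and the constant function would violate (b). So the ideal is zero.

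Lemma 5 now provides $\mu_s$. The coordinate $x(0)$ is the parity of a Poisson variable of mean $s$, which gives the stated probability.

**Entropy.** Let $B=[0,2^n)^2$, and write $\alpha=a+2^n\alpha'$ with $a\in B$. The pattern $x_\alpha|_B$ is determined by $a$ and the four bits $1_Z(\alpha'-\epsilon)$, $\epsilon\in\{0,1\}^2$. It vanishes if all four bits vanish. So there are at most $16\cdot4^n$ patterns. The number $\mathcal N$ of Poisson points with a nonzero pattern is Poisson with mean at most $4s(4/3)^n$. Therefore
$$H_{\mu_s}(x|_B)\le H(\mathcal N)+\mathbb E\mathcal N\cdot\log(16\cdot4^n)=O\big(n(4/3)^n\big)=o(2^n).$$
For any finite window and any $v$, a number of consecutive $v$-translates of the window proportional to $2^n$ fits inside a translate of $B$. Hence $\sigma^v$ has zero entropy. ∎

**Sharpness.** The following argument is known; see [P2]. Suppose an invariant measure $\mu$ on $X_{\rm Led}$ is mixing for $\sigma^{e_1}$. Then
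$$\widehat\mu(r)=\widehat\mu\big((1+t)^{2^n}r\big)=\widehat\mu\big(r+t^{2^n}r\big)\longrightarrow\widehat\mu(r)^2 .$$
So $\widehat\mu$ is the indicator of an ideal. Thus $\mu$ is Haar measure or is finitely supported, and in the latter case mixing forces $\mu=\delta_0$.

**A consequence.** If $\nu$ is ergodic, so is $\nu*\mu_s$, because $\mu_s$ is weakly mixing. Letting $s$ run from $0$ to $\infty$ shows that *the space of ergodic invariant measures on $X_{\rm Led}$ is contractible*. For ×2, ×3, that space is conjecturally countable.

## 4. Frobenius operators

In Sections 4–6, $R$ is a regular integral domain of characteristic $p$. We are given an injective homomorphism $v\mapsto u^v$ from $\mathbb Z^d$ to $R^\times$, with $d\geq 1$, whose image generates $R$ as a ring.

Let $K$ be the fraction field of $R$, and let $k$ be the algebraic closure of $\mathbb F_p$ in $K$. The field $k$ is finite, and $k\subset R$ because $R$ is integrally closed. Using the trace $k\to\mathbb F_p$, identify the dual group of $R$ with
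$$X=\operatorname{Hom}_k(R,k),\qquad(\sigma^vx)(r)=x(u^vr).$$
For $t\ge0$, let $W_t$ be the $k$-span of $\{u^v:|v|\le t\}$. It is a finite set. We write $K^Q$ for the field of $Q$-th powers, and $K^QW$ for the span of a set $W$ over that field.

An *operator of degree $Q$* is an additive map $D:R\to R$ satisfying
$$D(r^Qr')=rD(r').$$
Degrees multiply under composition.

We use the theorem of Hochster and Huneke that regular $F$-finite rings are strongly $F$-regular [HH, Thm. 3.1]. For our ring it says:

> For every $0\ne g\in R$ there is an operator $T$, of some degree $p^e>1$, with $T(g)=1$.

Composing $T$ with iterates of $r\mapsto T(gr)$, we can replace $e$ by any multiple of $e$.

Fix an operator $C$ with $C(1)=1$ whose degree $q$ is a power of $|k|$. **From now on all degrees are positive powers of $q$.** In particular all operators are $k$-linear.

If $D$ has degree $Q$, then $D(u^{a+Qw})=u^wD(u^a)$. Taking $a\in[0,Q)^d$ shows that there is a constant $c_D\geq0$ with
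$$D(W_t)\subset W_{t/Q+c_D}\quad\text{for all }t.$$
Put $c=2c_C+1$. Call $D$ *tame* if we can take $c_D=c$. The operator $C$ is tame.

A composition $E$ of tame operators, of total degree $Q$, maps $W_t$ into $W_{t/Q+2c}$. Set $W=W_{2c+3}$. Then
$$E\big(u^{Qb}W_{3Q}\big)\subset u^bW\qquad(b\in\mathbb Z^d).\tag{5}$$

We also note that
$$\text{for all } r\neq0 \text{ and } n\geq1,\text{ there is }a\in[0,q^n)^d\text{ with }C^n(u^ar)\ne0.\tag{6}$$
Otherwise $C^n$ would vanish on $rR$, whereas $C^n(r^{q^n})=r$.

**Lemma 6.**

1. A finite $k$-linearly independent subset of $K$ is $K^Q$-linearly independent for all large $Q$.
2. There is a constant $c_0$ with the following property. For every $Q$ and every $K^Q$-subspace $U\subset K$, the set $\{a:u^a\in U\}$ consists of at most $c_0(\dim U)^d$ classes modulo $Q$.

*Proof.* For $z\in K\setminus k$ there is a valuation $\nu:K^\times\to\mathbb Z$ with $\nu(z)\ne0$. To obtain it, extend $z$ to a transcendence basis and extend the $z$-adic valuation to $K$. It follows that $\bigcap_QK^Q=k$.

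(1) Let $V_Q$ be the $K$-span of the vectors of coefficients of $K^Q$-linear relations among the given elements. The spaces $V_Q$ decrease, so they stabilize. The reduced echelon basis of the stable space has entries in every $K^Q$, hence in $k$. Its vectors are then $k$-linear relations, so the stable space is zero.

(2) For $v\ne0$ the element $u^v$ has infinite order, so $u^v\notin k$. Hence there are valuations $\nu_1,\dots,\nu_d$ for which the integer matrix $\Lambda:a\mapsto(\nu_i(u^a))_i$ is nonsingular.

Elements whose $\nu_i$-values are distinct modulo $Q$ are independent over $K^Q$. So each $\nu_i$ takes at most $\dim U$ values modulo $Q$ on $U\setminus\{0\}$. The kernel of $\Lambda$ modulo $Q$ has at most $|\det\Lambda|$ elements. Take $c_0=|\det\Lambda|$. ∎

**Lemma 7.** Each of the following can be achieved by a tame operator $D$ of any sufficiently large degree.

1. $D|_F=\eta$, for a given finite $k$-subspace $F\subset R$ and a given $k$-linear map $\eta:F\to k$.
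2. $D(1)=1$ and $D(U\cap R)=0$, for a given $K^{Q_1}$-subspace $U\subset K$ with $1\notin U$.

*Proof.* In case (1), choose $Q_1$ by applying Lemma 6(1) to a basis of $F$. In either case, linear algebra over $K^{Q_1}$ gives an additive map $\psi:K\to K$ with the required values and with $\psi(r^{Q_1}r')=r\psi(r')$.

Since $R$ is finitely generated over its subring of $Q_1$-th powers, $g\psi(R)\subset R$ for some $0\ne g\in R$. Choose an operator $T$ with $T(g)=1$, and put $D'(r)=T(g\psi(r))$.

The operator $D=C^jD'$ agrees with $\psi$ at each $r\in R$ for which $\psi(r)\in k$. We can take $c_D=c_{D'}q^{-j}+2c_C$, so $D$ is tame for all large $j$. ∎

## 5. The intensity measure

**Proposition 8.** There is a measure $m$ on $X\setminus\{0\}$, invariant under the shifts and under $k^\times$, that satisfies the hypotheses of Lemma 5.

We will arrange the analogue of (4). Given any nonzero local pattern, the configuration vanishes on a distant window with conditional probability bounded below.

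*Proof.* **Construction.** Since $W$ is finite, there is $b_0$ such that $1\notin u^bW$ whenever $|b|\ge b_0$. By Lemma 7(1), we can choose the following tame operators, all of one degree $q^\ell$:

- for each $k$-linear $\eta:W\to k$, an operator $D_\eta$ with $D_\eta|_W=\eta$;
- for each $b$ with $b_0\le|b|\le q(b_0+1)+1$, an operator $D_b$ with $D_b(1)=1$ and $D_b(u^bW)=0$.

Let $\mathcal D$ be the finite set consisting of these operators and $C$.

A *letter* is a pair $(D,a)$ with $D\in\mathcal D$ and $a\in\mathbb Z^d\cap[0,\deg D)^d$. It acts by $r\mapsto D(u^ar)$, and its length is $\log_q\deg D\in\{1,\ell\}$. A word acts by applying its letters from left to right. Its length $|P|$ is the sum of the lengths of its letters.

A word of length $N$ acts as $r\mapsto E(u^ar)$, where $E$ is the composition of its operators. For a fixed sequence of operators, each $a\in[0,q^N)^d$ occurs exactly once.

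For a word $P$, let $P^*$ denote pushforward of measures by $y\mapsto y\circ P$. With $\lambda$ the Haar measure on $X$, put
$$m_N=\sum_{|P|=N}P^*\lambda .$$
The summand associated with $E(u^a\,\cdot)$ depends only on $a\bmod q^N$, because $\lambda$ is shift-invariant. So $m_N$ is shift-invariant. It is also $k^\times$-invariant.

Let $\mathcal P$ be a set of words of length at most $N$, none a prefix of another. Then
$$m_N\ge\sum_{P\in\mathcal P}P^*m_{N-|P|},\tag{7}$$
with equality if every word of length $N$ has a prefix in $\mathcal P$.

Put $\omega_N=m_N\{x(1)\ne0\}$. Each finite subspace $F$ lies in the span of finitely many $u^v$. So invariance gives
$$m_N\{x|_F\ne0\}\le c_F\,\omega_N,\tag{8}$$
with $c_F$ independent of $N$. There is also a constant $A$ such that
$$0<\omega_{N-1}\le\omega_N\le A\,\omega_{N-1}.\tag{9}$$
The lower bound follows from (7) with the single letter $(C,0)$. For the upper bound, decompose by the first letter and use (8) and monotonicity.

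By (8), along some subsequence $m_N/\omega_N$ converges on every compact open subset of $X\setminus\{0\}$. The limit defines a Radon measure $m$ with the same invariance properties.

**Condition (a).** Finiteness follows from (8). Let $r\ne0$, and choose $n\geq1$ with $r\in W_{q^n}$. By (5) and (6), some word of length $n$ sends $r$ to a nonzero element of $W$. Appending a suitable letter $(D_\eta,0)$ sends $r$ to $1$. Now (7) and (9) give $m\{x(r)\ne0\}\ge A^{-n-\ell}$. By $k^\times$-invariance, the trace of $x(r)$ is also nonzero on a set of positive measure.

**Condition (b).** Put $\kappa=(|k|\,c_WA^{3\ell})^{-1}$. Fix a finite subspace $F$. We claim that for all large $|v|$ and all nonzero linear $\xi:F\to k$,
$$m\{x|_F=\xi,\ x|_{u^vF}=0\}\ge\kappa\,m\{x|_F=\xi\}.\tag{10}$$

Choose $n$ with $(b_0+1)q^n\le|v|<(b_0+1)q^{n+1}$, and choose $b\in\mathbb Z^d$ with $|v-q^nb|\le q^n$. Then $D_b$ is defined. For large $|v|$ we have $n>2\ell$ and $F\subset W_{q^{n-2\ell}}$.

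Let $\mathcal P$ consist of the words of length at least $n-2\ell$ that have no proper prefix with this property. Their lengths are less than $n-\ell$. By (5), $P(F)\subset W$ for each $P\in\mathcal P$.

Let $J$ be the number of pairs $(P,\eta)$, with $P\in\mathcal P$ and $\eta:W\to k$ linear, such that $\eta\circ P|_F=\xi$. Every such $\eta$ is nonzero. For $N\ge n+\ell$, (7)–(9) give
$$m_N\{x|_F=\xi\}\le J\,c_W\,\omega_{N-n+2\ell}.\tag{11}$$

For each of these pairs form the word
$$P'=P\,(D_\eta,0)\,(C,0)^{\,n-\ell-|P|}\,(D_b,0).$$
These are $J$ distinct words of length $n+\ell$. Each satisfies $P'(r)=\xi(r)$ for $r\in F$, because $C$ and $D_b$ fix $k$.

By (5), the prefix of $P'$ of length $n$ maps $u^vF$ into $u^bW$. The last letter kills this space, so $P'(u^vF)=0$. Thus (7) gives
$$m_N\{x|_F=\xi,\ x|_{u^vF}=0\}\ge J\,m_{N-n-\ell}\{y(1)=1\}\ge J\,\omega_{N-n-\ell}/|k| .$$
Comparing this with (11), using (9), and passing to the limit proves (10).

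Now let $f,g$ be functions of $x|_F$ that vanish when $x|_F=0$. As $F$ varies, these are dense in $L^2(m)$. The function $f\circ\sigma^v$ vanishes wherever $x|_{u^vF}=0$. So for large $|v|$, (10) gives
$$|\langle f\circ\sigma^v,g\rangle|\le\|f\|_2\,\big\|g\,1_{\{x|_{u^vF}\ne0\}}\big\|_2\le\sqrt{1-\kappa}\,\|f\|_2\|g\|_2 .$$
Since $\kappa$ does not depend on $F$, condition (b) follows. ∎

## 6. A weakly mixing invariant set

Poisson sums have full support because arbitrarily many summands can overlap. We now bound the overlap, while keeping enough freedom to join any two patterns.

**Proposition 9.** Let $0\ne r_0\in R$. There is a closed set $Y\subset X$, containing $0$ and invariant under the shifts and $k^\times$, with the following properties.

1. No nontrivial character of $X$ is trivial on $Y$.
2. Some character of the group $r_0\mathbb F_p[u^{e_1}]$ is not the restriction of a point of $Y$.
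3. For every primitive $v_0\in\mathbb Z^d$ and all nonempty open $O,O'\subset Y$, the set $\{n\ge0:\sigma^{nv_0}O\cap O'\ne\emptyset\}$ contains arbitrarily long intervals.

Property (3) is the standard return-time criterion for topological weak mixing of $\sigma^{v_0}$. Weak mixing passes to powers, so every $\sigma^v$ with $v\neq0$ is weakly mixing on $Y$.

*Proof.* **Step 1: constants.** For a degree $Q_1$, put
$$\mathcal E=\{a\in\mathbb Z^d:1\in u^aK^{Q_1}W\},\qquad U=\sum_{a\in\mathcal E}u^aK^{Q_1}W .$$
Note that $0\in\mathcal E$. By Lemma 6(2), the number of classes modulo $Q_1$ in $\mathcal E$ is bounded independently of $Q_1$. Hence so is $\dim U$. Applying the lemma again, $\{b:u^b\in U\}$ consists of at most $c_1$ classes, with $c_1$ independent of $Q_1$.

Fix $Q_1>2c_1$ and put $h=Q_1^d$. The multiples of a primitive vector occupy $Q_1$ classes modulo $Q_1$. So every primitive $v_0$ has a positive multiple $b$ with
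$$1\notin u^bU\qquad\text{and}\qquad1\notin u^{-b}U.\tag{12}$$

**Step 2: the set.** Take $n_0$ large and put $F_0=W_{q^{n_0}}$. A *piece* is a map
$$P(r)=E\,C^{n_0}(u^{a_P}r),$$
where $a_P\in\mathbb Z^d$ and $E$ is a possibly empty composition of tame operators. The piece is *active at* $w\in\mathbb Z^d$ if $P(u^wF_0)\ne0$.

A finite family of pieces is *admissible* if at most $2h$ of them are active at each $w$. Following the pieces by further tame operators preserves admissibility. Define
$$Y=\overline{\Big\{\sum_iy_i\circ P_i:\ (P_i)\text{ admissible},\ y_i\in X\Big\}} .$$
This set contains $0$ and has the required invariance. A single piece is admissible, so (6) gives property (1).

By (5), the restriction of $y\circ P$ to $F_0$ has the form $r\mapsto\eta(C^{n_0}(u^ar))$, with $a\in[0,q^{n_0})^d$ and $\eta:W\to k$ linear. So the points of $Y$ have at most
$$\big(q^{n_0d}|W|\big)^{2h}$$
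different restrictions to $F_0$. On the other hand, $u^{e_1}$ is transcendental over $\mathbb F_p$. So for large $n_0$ the group $F_0\cap r_0\mathbb F_p[u^{e_1}]$ has at least $p^{q^{n_0}/2}$ characters. Since $h$ does not depend on $n_0$, we can fix $n_0$ so that property (2) holds.

**Step 3: preparing two patterns.** Fix a primitive $v_0$ and a multiple $b$ satisfying (12). By Lemma 7(2), there are tame operators of a common degree $Q>\max(Q_1,|b|)$, all fixing $1$, as follows:

- $D^+$ kills $R\cap u^bU$, and $D^-$ kills $R\cap u^{-b}U$;
- for each class $a\bmod Q_1$ outside $\mathcal E$, an operator $\Delta_a$ kills $R\cap u^aK^{Q_1}W$.

For $a\in\mathcal E$ put $\Delta_a=D^+$. We now have $h$ operators $\Delta_a$, indexed by $\mathbb Z^d/Q_1\mathbb Z^d$.

Let $x=\sum_{i\in I}y_i\circ P_i$ and $x'=\sum_{j\in J}y_j\circ P_j$ come from admissible families, with $I$ and $J$ disjoint. Fix $F=W_t\supset F_0$ and $\tau>0$. To prove (3), it suffices to find a positive multiple $v^*$ of $v_0$ with the following property. Whenever $|v-v^*|\le\tau$, some $z\in Y$ satisfies
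$$z|_F=x|_F,\qquad(\sigma^vz)|_F=x'|_F.\tag{13}$$

By Lemma 7(1), we may follow each $P_i$, $i\in I\cup J$, by a tame operator that agrees with $y_i$ on $P_i(F)$. Keep the name $P_i$ for the resulting piece. Every piece now maps $F$ into $k$, and
$$\sum_{i\in I}P_i|_F=x|_F,\qquad\sum_{j\in J}P_j|_F=x'|_F .$$
We can also arrange that all pieces have the same degree $S_0\ge\max_i|a_{P_i}|+t+\tau$.

**Step 4: joining the patterns.** We append $L$ further operators of degree $Q$ to every piece, one at each level $n=0,\dots,L-1$. The levels are assigned as follows.

- For each $h$-element subset $I'\subset I$ there is one level. At it, the members of $I'$ use the $h$ operators $\Delta_a$, one each, and all other pieces use $D^-$.
- For each $h$-element subset $J'\subset J$ there is one level. At it, the members of $J'$ use the $h$ operators $\Delta_a$, one each, and all other pieces use $D^+$.
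- At one final level, all members of $I$ use $D^+$ and all members of $J$ use $D^-$.

Let $E_i$ be the composition of the operators appended to $P_i$. It fixes $k$. Put $S_n=S_0Q^n$ and $v^*=\sum_{n<L}S_nb$. Given $v$ with $|v-v^*|\le\tau$, define new pieces
$$\widetilde P_i(r)=E_iP_i(r)\quad(i\in I),\qquad\widetilde P_j(r)=E_jP_j(u^{-v}r)\quad(j\in J).$$

Fix $w\in\mathbb Z^d$ and a level $n$, and put $a=\lfloor w/S_n\rfloor$. Since $|b|<Q$, the vector $v^*$ is within $S_n$ of $S_n(b+Qb')$ for some $b'\in\mathbb Z^d$. Also $|w-S_na|\le S_n$, and all remaining offsets total at most $S_0$. So by (5), just before level $n$ the image of $u^wF$ lies in
$$u^aW\quad\text{for pieces in }I,\qquad u^{a-b}K^{Q_1}W\quad\text{for pieces in }J.\tag{14}$$

*The combined family is admissible.* Suppose all members of an $h$-element set $I'\subset I$ are active at $w$. Consider the level assigned to $I'$. There we must have $a\in\mathcal E$, since otherwise the member using $\Delta_a$ would be killed. By (14), the images for all pieces in $J$ then lie in $u^{-b}U$, and $D^-$ kills them. So no piece in $J$ is active at $w$.

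Similarly, suppose $h$ members of $J$ are active at $w$. Then $a-b\in\mathcal E$ at their level, so $D^+$ kills the images for all pieces in $I$.

Thus at each $w$, either only one of the two families is active, or each contributes fewer than $h$ active pieces. In both cases at most $2h$ pieces are active.

*Neither family disturbs the other's pattern.* Apply (14) with $w=0$ at the final level. Since $0\in\mathcal E$, we get $\widetilde P_j(F)=0$ for $j\in J$. For $i\in I$, the same estimate puts the image of $u^vF$ before the final level in $u^bK^{Q_1}W\subset u^bU$. Hence $\widetilde P_i(u^vF)=0$.

Choose $y\in X$ with $y(1)=1$. Then $z=\sum_{i\in I\cup J}y\circ\widetilde P_i$ belongs to $Y$ and satisfies (13). ∎

## 7. Proofs of the general results

Let $X$ now be any nonzero mixing group shift. Its dual $M$ is a finitely generated module over $\mathbb Z[u_1^{\pm1},\dots,u_d^{\pm1}]$, killed by a positive integer. Mixing means that $u^v-1$ is injective on $M$ for every $v\ne0$; see [S].

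**Reduction to a regular domain.** An associated prime of $M$ gives a submodule $M_0$ isomorphic to a quotient domain $R_0$ of the Laurent polynomial ring. This domain has prime characteristic, and $v\mapsto u^v$ is injective in it.

Let $\Sigma$ be the multiplicative set generated by the elements $u^v-1$, $v\neq0$. Put
$$M'=\{r\in M:\ \Sigma r\cap M_0\ne\emptyset\}.$$
Each $u^v-1$ with $v\neq0$ is injective on $M/M'$. Consequently:
$$\text{for }\gamma,\gamma'\in M/M'\text{ not both zero, }u^v\gamma=\gamma'\text{ has at most one solution }v.\tag{15}$$
Also $M'$ embeds in $\Sigma^{-1}R_0$. Being finitely generated, it is isomorphic to a nonzero ideal of $R_0$.

If $R_0$ is regular, put $R=R_0$. Otherwise generic smoothness gives a nonzero nonunit $g$ such that $R=R_0[1/g]$ is regular. In that case $(v,n)\mapsto u^vg^n$ is injective, so Sections 4–6 apply with $d+1$ in place of $d$. Their conclusions then hold for the subgroup $\mathbb Z^d$.

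In both cases we have surjective $\mathbb Z^d$-equivariant homomorphisms
$$\widehat R\longrightarrow\widehat{M'}\xleftarrow{\ \pi\ }X .$$

**Proof of Theorem 2.** Proposition 8 and Lemma 5 give measures on $\widehat R$. Let $\nu_s$ be their images on $\widehat{M'}$. Let $\mu_s$ be the lift of $\nu_s$ to $X$ that is invariant under translation by $\ker\pi$.

The measure $\mu_s$ is invariant and has full support. Its Fourier transform equals $\widehat\nu_s$ on $M'$ and vanishes elsewhere. So the $\mu_s$ are distinct, are non-Haar, and converge to Haar measure.

We have an orthogonal decomposition $L^2(\mu_s)=\bigoplus_{\gamma\in M/M'}H_\gamma$, where $H_\gamma$ is the closed span of the characters in the coset $\gamma$. The shift $\sigma^v$ sends $H_\gamma$ to $H_{u^v\gamma}$. By (15), correlations on $\bigoplus_{\gamma\ne0}H_\gamma$ tend to zero. On $H_0=L^2(\nu_s)$ we already have a correlation gap. So $\mu_s$ has one too. Finally, distinct ergodic measures are singular. ∎

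**Proof of Theorem 3.** Apply Proposition 9 with $0\neq r_0\in M'$. Let $Y'\subset\widehat{M'}$ be the image of the resulting set, and put $Y=\pi^{-1}Y'$. By property (2), $Y\ne X$. By property (1) and the inclusion $\ker\pi\subset Y$, the set $Y$ generates a dense subgroup of $X$.

We check that property (3) passes from $Y'$ to $Y$. Let $F\subset M$ be a finite subgroup, and let $x,x'\in Y$, viewed as characters of $M$. Suppose that $z\in Y'$ agrees with $x$ on $F\cap M'$, and that $\sigma^vz$ agrees with $x'$ there.

By (15), for all but finitely many $v$, a relation $f+u^vf'\in M'$ with $f,f'\in F$ forces $f,f'\in M'$. For such $v$ the formula
$$r+f+u^vf'\longmapsto z(r)\,x(f)\,x'(f')$$
defines a character of $M'+F+u^vF$. Extend it to $M$. The extension lies in $Y$ and agrees with $x$ on $F$, and its $v$-shift agrees with $x'$ on $F$. So only finitely many return times are lost.

Hence every nonzero translation is weakly mixing on $Y$. Since $Y$ has more than one point, it is infinite.

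Finally, suppose $Y$ is covered by finitely many cosets of a closed subgroup $Z$ that is invariant under some $\sigma^v$, $v\ne0$. One coset contains a nonempty open subset $O$ of $Y$. The set
$$\{(y,y')\in Y^2:y-y'\in Z\}$$
is closed, is invariant under $\sigma^v\times\sigma^v$, and contains $O\times O$. By weak mixing it is all of $Y^2$. Since $0\in Y$, we get $Y\subset Z$, and therefore $Z=X$. So the only intersection set containing $Y$ is $X$. ∎

**Proof of Corollary 4.** The two spaces are dual to $\mathbb F_p[t^{\pm1}]$ and $\mathbb F_p[t]$. The given maps are dual to multiplication by nonzero elements of these rings.

Let $u_1=t,u_2,\dots,u_d$ be distinct monic irreducible polynomials that include all irreducible factors of those elements. Put $R=\mathbb F_p[u_1^{\pm1},\dots,u_d^{\pm1}]\subset\mathbb F_p(t)$. This ring is regular. Apply Lemma 5 and Propositions 8 and 9, with $r_0=1$.

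The resulting measures and set are invariant under all of $R^\times=\mathbb F_p^\times u^{\mathbb Z^d}$. Each nonscalar unit is weakly mixing for them, because one of its powers is some $u^v$ with $v\ne0$.

Restrict characters to $\mathbb F_p[t^{\pm1}]$ or $\mathbb F_p[t]$. Full support and weak mixing are preserved. The measures remain distinct by (2), and the set remains proper by Proposition 9(2). It has more than one point by Proposition 9(1), so it is infinite. ∎

## 8. What remains open

The constructions depend on Frobenius and do not address the original ×2, ×3 conjecture. Our measures have full support, and our sets contain the fixed point $0$. I do not know whether Ledrappier's shift has an infinite *minimal* weakly mixing subsystem.
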